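# Quasirandom Unit Cells with the Optimal Rate in Stochastic Homogenization

Claude

*Autonomous unpublished manuscript*

**Abstract.** The effective coefficients of a random medium are usually computed by solving a cell problem on a periodic sample. In dimension $d$, a sample of side $L$ drawn at random incurs an error of order $L^{-d/2}$. The method of special quasirandom structures seeks to do better by choosing the sample, but its existing analysis improves only the constant. This paper determines the exponent that a well-chosen cell can reach. We consider media of finite range generated by independent labels, including checkerboards, random inclusions and Voronoi polycrystals with one seed per lattice cube. We prove that there is a single cell whose error is at most $L^{-d}$ times a power of $\log L$, simultaneously for all values of the material parameters. The exponent $d$ cannot be improved. Such a cell is produced by a randomized algorithm that solves polynomially many cell problems and is not given the homogenized tensor. The proof combines stability estimates for the cell problem with a discrepancy theorem for nonlinear functions of independent bits.

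## 1. Introduction

Homogenization replaces a rapidly varying coefficient by a constant effective tensor. For a random medium this tensor is defined by a limit of infinite volume, and in computations it is approximated on a finite periodic cell. The error has two parts: a bias of order $L^{-d}$, and a much larger fluctuation of order $L^{-d/2}$. Materials scientists have long tried to suppress the fluctuation by designing a cell that is more typical than a random one. Such a cell is reused for many constituent materials, so it should be accurate for all of them at once.

Our aim is to find the best rate that a designed cell can achieve. To our knowledge, no exponent better than $d/2$ was known. We show that the fluctuation can be removed down to the size of the bias, up to logarithms, and that in general one can go no further.

Subsection 1.1 formulates the problem and lists the contributions. Subsection 1.2 reviews earlier work. Subsection 1.3 states the stability estimates on which the proofs rest.

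### 1.1. Problem Formulation

Let $d\ge2$ and $Q_z=z+[-\frac12,\frac12)^d$ for $z\in\mathbb Z^d$. Each site carries a *label* $X_z\in[0,1)^r$. The labels and a vector $t\in[-1,1]^P$ of *material parameters*, $P\geq 1$, determine the coefficient
$$a(x)=\mathsf a\big(x-z,\,(X_{z+y})_{|y|_\infty\le\ell};\,t\big),\qquad x\in Q_z, \tag{1.1}$$
where $\mathsf a$ is a Borel function and $\ell$ is a fixed integer. In the random medium the labels are independent and uniformly distributed.

Write $X^{[b]}$ for the labels with every coordinate truncated to $b$ binary digits. We make three assumptions.

- **(H1)** For real $t$, the matrix $\mathsf a$ is symmetric and $I\le\mathsf a\le\Lambda I$.
- **(H2)** The map $t\mapsto\mathsf a$ extends holomorphically to the complex $\epsilon_0$-neighborhood of $[-1,1]^P$, and $|\mathsf a|\le C_0$ there.
- **(H3)** There is $\gamma>0$ such that, for all $b$ and all real $t$,
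$$\mathbb E\int_{Q_0}|\mathsf a(x,X;t)-\mathsf a(x,X^{[b]};t)|\,dx\le C_02^{-\gamma b}.$$

The coefficient may be discontinuous, and its interfaces may move with the labels.

A *cell* of side $L$ is an $L$-periodic array of labels $X$. It has $N=L^d$ sites. Its effective tensor is the symmetric matrix defined by
$$\xi\cdot A_L(X;t)\xi=\min_{\phi\ \text{periodic}}\big\langle(\xi+\nabla\phi)\cdot a\,(\xi+\nabla\phi)\big\rangle, \tag{1.2}$$
where $\langle\cdot\rangle$ is the average over the torus. The homogenized tensor is
$$\overline A(t)=\lim_{L\to\infty}\mathbb E\,A_L(X;t), \tag{1.3}$$
where the $N$ labels are independent and uniform. For the periodic repetition of a cubic sample, this convergence is proved in [11]. Our coefficient differs from that one on a volume fraction $O(1/L)$, which does not affect the limit by (1.5) below.

We measure the quality of a cell by
$$\mathcal E(X)=\sup_{t\in[-1,1]^P}|A_L(X;t)-\overline A(t)|. \tag{1.4}$$
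Throughout, $C$ and $c$ denote positive constants that depend only on $d,r,\ell,P,\Lambda,\epsilon_0,C_0,\gamma$.

The contributions are as follows.

1. We prove that there are cells with $\mathcal E(X)\le CL^{-d}(\log L)^{6P+8}$, and we bound from below the probability of finding one by sampling.
2. We give a randomized algorithm that constructs such a cell from polynomially many cell problems.
3. We prove that the exponent $d$ is optimal, already for the two-phase checkerboard at every volume fraction.

Section 2 describes microstructures covered by the assumptions. Section 3 defines the construction and states the theorems. Appendices A and B prove the stability estimates and the theorems. Appendix C verifies the examples, and Appendix D treats the implementation.

### 1.2. Literature Review

For independent conductances on a lattice, Gloria, Neukamm and Otto [16] bounded the fluctuation of the periodic approximation by $CL^{-d/2}$ and its bias by $CL^{-d}\log^dL$. Gloria and Nolen [17] proved a central limit theorem at the scale $L^{-d/2}$. Clozeau, Josien, Otto and Xu [13] identified the bias at order $L^{-d}$ for Gaussian ensembles. Our bound on the bias follows their idea of interpolating between ensembles, in a discrete form.

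Special quasirandom structures were introduced for alloys by Zunger, Wei, Ferreira and Bernard [24], and were used for elastic constants in [23]. Le Bris, Legoll and Minvielle [18] adapted them to homogenization by selecting samples on which a few statistics are close to their means. The closest result to ours is due to Fischer [15]. He proved that such a selection reduces the variance by essentially the fraction that the chosen statistics explain. This can be a large gain, but the resulting error bound is still of order $L^{-d/2}$. Other methods of variance reduction are surveyed in [8], and the cost of computing $\overline A$ is studied in [21].

The analytic dependence of the effective tensor on the phases goes back to Bergman [6]. Bogdan [9] recently characterized the isotropic two-phase conductivity functions in three dimensions as limits of the responses of finite networks. That result also uses one geometry for all contrasts, but it gives no rate in the size of the network.

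Our construction belongs to discrepancy theory. Rounding within the kernel of a list of linear constraints is due to Beck and Fiala [4], and the versions based on random walks are due to Bansal [3] and to Lovett and Meka [19]. Our step sizes are those of stochastic localization [14, 12].

Two features of the present problem require more. The constraints are nonlinear, and their derivatives are small only on typical configurations. We address both by comparing the law of the constrained walk, pointwise, with the product measure.

### 1.3. Stability Estimates

We use two published results. The first allows interfaces to move. It is proved by Bhattacharya, Kovachki, Rajan, Stuart and Trautner [7, Proposition 1.3], building on [20, 10].

**Proposition 1.1.** *There are $q\in(2,\infty)$ and $C$, depending only on $d$ and $\Lambda$, with the following property. Let $a,a'$ be symmetric coefficients on the unit torus with $I\le a,a'\le\Lambda I$. Let $\phi,\phi'$ be their minimizers in (1.2) for a unit vector $\xi$. Then $\|\nabla\phi-\nabla\phi'\|_{L^2}\le C\|a-a'\|_{L^q}$.*

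We have $A_L\xi=\langle a(\xi+\nabla\phi)\rangle$, and the coefficients are bounded. After rescaling, it follows that
$$|A_L(a)-A_L(a')|\le C\langle|a-a'|\rangle^{1/q}. \tag{1.5}$$

The second result is the large-scale Lipschitz estimate of Armstrong and Smart [2]. We take it from [1, Theorem 3.3], with the exponent $s=d/2$. The gradient form below follows from it by the Caccioppoli and Poincaré inequalities.

**Proposition 1.2.** *Let $a$ be a $\mathbb Z^d$-stationary symmetric random field with $I\le a\le\Lambda I$ and a finite range of dependence. There is a random variable $\mathcal X\geq1$ with $\mathbb E\exp((\mathcal X/C)^{d/2})\le2$ such that every solution $u\in H^1(B_R)$ of $\nabla\cdot a\nabla u=0$ satisfies*
$$\rho^{-d}\int_{B_\rho}|\nabla u|^2\le CR^{-d}\int_{B_R}|\nabla u|^2,\qquad \mathcal X\le\rho\le R.$$
*The constant depends only on $d$, $\Lambda$ and the range.*

We next quantify the effect of changing one or two labels. The label at $z$ affects the coefficient only in $\widetilde Q_z=z+[-\ell-\frac12,\ell+\frac12]^d$. Put $R_0=d(\ell+1)$, so that $\widetilde Q_z\subset B_{R_0}(z)$, and assume from now on that $L\ge4R_0$.

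Let $\mathbb T$ be a rectangular torus each of whose sides is $L$ or $2L$. Define $K(z;a)$ as the least $K\ge1$ such that
$$\int_{\widetilde Q_z}|\nabla u|^2\le KR^{-d}\int_{B_R(z)}|\nabla u|^2 \tag{1.6}$$
for all $R\in[R_0,L/4]$ and all solutions $u\in H^1(B_R(z))$ of $\nabla\cdot a\nabla u=0$. Fix a unit vector $\xi$, and let $F(a)$ be the minimum in (1.2) on $\mathbb T$.

**Proposition 1.3.** *Let $a^{ij}=a+i\beta+j\beta'$, for $i,j\in\{0,1\}$, be symmetric coefficients between $I$ and $\Lambda I$. Assume that $\beta$ is supported in $\widetilde Q_z$ and $\beta'$ in $\widetilde Q_{z'}$. Let $K$ be the largest of the numbers $K(z;a^{ij})$ and $K(z';a^{ij})$. The following hold.*

1. *$|F(a^{10})-F(a^{00})|\le CK/|\mathbb T|$.*
2. *If the distance $\rho$ between $z$ and $z'$ in $\mathbb T$ is at least $3R_0$, then*
$$|F(a^{11})-F(a^{10})-F(a^{01})+F(a^{00})|\le CK^2\rho^{-d}/|\mathbb T|.$$

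The last estimate controls the bias. Let $\mathbb P_b$ and $\mathbb E_b$ refer to independent labels, each uniformly distributed over the labels with $b$ binary digits.

**Proposition 1.4.** *For all $b$ and all real $t$,*
$$|\mathbb E_bA_L(X;t)-\overline A(t)|\le C\big(L^{-d}+2^{-\gamma b/q}\big).$$

## 2. Microstructures

The following three classes satisfy (H1)–(H3); see Appendix C. In each of them, a constituent conductivity is written as
$$A=I+\lambda T^2, \tag{2.1}$$
where $\lambda>0$ is fixed and $T$ is a symmetric matrix whose entries are coordinates of $t$. Every symmetric matrix between $I$ and $(1+\lambda)I$ has this form.

**Checkerboards.** Each cube $Q_z$ is filled with one of $n$ phases, with probabilities $p_1,\dots,p_n$. The conductivities $A_1,\dots,A_n$ are of the form (2.1), so that $P=nd(d+1)/2$.

**Random Inclusions.** Each site carries a ball with center in $Q_z$ and radius at most one. The center and the radius are Lipschitz functions of the label. The union of the balls has one conductivity and its complement has another.

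**Voronoi Polycrystals.** Each cube contains one uniformly distributed seed. The Voronoi cell of that seed has conductivity $O_z^TAO_z$, where the rotation $O_z$ is a Hölder continuous function of the remaining coordinates of the label.

## 3. Approximation Results

### 3.1. Definition of the Balancing Walk

Let $M\ge2$, and let $F_1,\dots,F_m:\{0,1\}^M\to[-1,1]$. We seek one point $\omega$ at which every $F_j$ is close to its mean under the uniform measure $\mathbb P$.

Let $\partial_eF$ be the value of $F$ with bit $e$ set to one, minus its value with that bit set to zero. Define
$$\Delta(\omega)=\max_{j,e}\Big(|\partial_eF_j(\omega)|+\sum_{e'\ne e}|\partial_e\partial_{e'}F_j(\omega)|\Big).$$
For $\theta\in(0,1)^M$, let $\mathbb P_\theta$ be the product measure with means $\theta_e$, and put
$$\widehat\omega_e=\omega_e-\theta_e,\qquad D_e=\theta_e(1-\theta_e),\qquad V_j=\mathbb E_\theta[F_j\widehat\omega]\in\mathbb R^M.$$

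**Definition 3.1 (Balancing Walk).** Set $\eta=M^{-5}$ and $S=\lceil8\eta^{-2}\log M\rceil$. Start from $\theta=(\frac12,\dots,\frac12)$ and repeat the following steps $S$ times.

1. Choose an orthogonal projection $\Pi$ of rank at most $m$, possibly at random, such that, conditionally on the past,
$$\mathbb E|(I-\Pi)V_j|^2\le M^{-2},\qquad j=1,\dots,m. \tag{3.1}$$
2. Draw a new vector $\zeta$ of independent uniform signs, and put $h=(I-\Pi)\zeta$.
3. Replace each $\theta_e$ by $\theta_e+\eta D_eh_e$.

At the end, output a sample $\omega$ from $\mathbb P_\theta$.

The projection onto the span of the $V_j$ always satisfies (3.1). The tolerance in (3.1) allows these vectors to be estimated by sampling.

**Proposition 3.2.** *Suppose that $\delta\ge1/M$ and $\mathbb P(\Delta>\delta)\le M^{-9m-3}$. Then the law $\nu$ of the output satisfies $\nu\le M^{9m}\,\mathbb P$ and, with an absolute constant $C$,*
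$$\mathbb E_\nu|F_j-\mathbb EF_j|\le Cm\,\delta\log M,\qquad j=1,\dots,m.$$

Independent sampling typically gives an error of order $\delta\sqrt M$. The proposition makes no nondegeneracy assumption on the covariance of the $F_j$. This matters here, because effective tensors at nearby parameter values are almost linearly dependent.

### 3.2. Main Theorems

The first theorem gives the existence of accurate cells, and shows that selection among quasi-polynomially many samples can find one.

**Theorem 3.3.** *Assume (H1)–(H3). For every $L\ge C$ there is a cell $X$ of side $L$ such that*
$$\mathcal E(X)\le CL^{-d}(\log L)^{6P+8}. \tag{3.2}$$
*Moreover, there is $b\le C\log L$ such that (3.2) holds with $\mathbb P_b$-probability at least $\exp(-C(\log L)^{P+1})$.*

The second theorem makes the construction polynomial. We count operations in exact real arithmetic, with access to uniform random numbers. A *solver* returns $A_L(X;t)$ to within $L^{-3d}$.

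**Theorem 3.4.** *Assume (H1)–(H3). For $L\geq C$ there is a randomized algorithm that uses at most $L^C$ operations and calls to a solver, and outputs a cell with*
$$\mathbb E\,\mathcal E(X)\le CL^{-d}(\log L)^{6P+8}.$$
*For checkerboards, the total cost including the solver is at most $L^C$.*

The third theorem shows that the exponent is optimal.

**Theorem 3.5.** *Let $p\in(0,1)$, and let $a=(2+t\,1_{\{X_z<p\}})I$ on $Q_z$, with $t\in[-1,1]$. There are $c_p>0$ and a set of integers $L$ of positive density such that every cell of side $L$ in this set satisfies*
$$\mathcal E(X)\ge c_p\,L^{-d}/\log L.$$

For checkerboards, the cells can be chosen without any bound on the contrast.

**Corollary 3.6.** *Fix $p_1,\dots,p_n$ and put $P=nd(d+1)/2$. There is one sequence of periodic arrangements of the $n$ phases, of sides $L$, with the following property. For all symmetric positive definite $A_1,\dots,A_n$,*
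$$|A_L-\overline A|=O\big(L^{-d}(\log L)^{6P+9}\big),$$
*uniformly on compact sets of such conductivities.*

### 3.3. Discussion

The content of Theorem 3.3 lies in the supremum in (1.4). A single scalar quantity could be tuned by changing one label at a time. Here the number of nonlinear constraints grows with $L$, and all of them are met to within a logarithmic multiple of the effect of one label.

The traditional conditions on a quasirandom structure can be imposed as well. In a checkerboard, consider the frequency of a prescribed arrangement of phases on at most $\log L$ sites. As a function of the digits of the labels, it has $\Delta\le C(\log L)^3/N$. Appending up to $(\log L)^P$ such frequencies to the list in Appendix B matches each of them to the accuracy (3.2).

Theorem 3.4 concerns the design of a reusable cell. Its polynomial has a high degree, and it does not lower the cost of computing $\overline A(t)$ for one value of $t$.

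## 4. Conclusions

Choosing the unit cell doubles the convergence exponent of the periodic approximation, from $d/2$ to $d$, uniformly in the material parameters. No larger exponent holds for the class of media considered here.

Several points are not settled. The powers of the logarithm in the upper and lower bounds do not match. The lower bound comes from the quantization of the volume fraction, so it does not exclude faster convergence along special sizes $L$, or for particular media with continuous labels. Media without a finite range of dependence are not covered. Finally, we have carried out no numerical experiments, and a practical version of the walk would need much larger steps than our proof allows.

# Appendices

## Appendix A. Proofs of Stability Estimates

We begin with the tail of the constant in (1.6).

**Lemma A.1.** *The number $K(z;a)$ depends only on the labels at $\ell^\infty$-distance less than $L/2$ from $z$. If these labels are independent and uniform with $b$ digits, then, for every real $t$,*
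$$\mathbb P(K(z;a)>y)\le Ce^{-c\sqrt y}.$$

*Proof.* The first statement follows from $L/4+\ell+\frac12<L/2$. We may therefore compute the probability with independent labels on all of $\mathbb Z^d$, where Proposition 1.2 applies.

Put $\mathcal X'=\max(\mathcal X,R_0)$. If $R\ge\mathcal X'$, then (1.6) holds with the constant $C\mathcal X'^d$, because $\widetilde Q_z\subset B_{\mathcal X'}(z)$. If $R<\mathcal X'$, it holds trivially with the constant $R^d\le\mathcal X'^d$. Hence $K\le C\mathcal X'^d$, and the tail bound follows. ∎

The next lemma is a bound on the Green's function. The duality argument is standard; see, for example, [5].

**Lemma A.2.** *Let $-\nabla\cdot a\nabla v=\nabla\cdot g$ on $\mathbb T$, with $g$ supported in $\widetilde Q_{z'}$. If the distance $\rho$ between $z$ and $z'$ is at least $3R_0$, then*
$$\|\nabla v\|_{L^2(\widetilde Q_z)}\le C\rho^{-d}\big(K(z;a)K(z';a)\big)^{1/2}\|g\|_{L^2}.$$

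*Proof.* Put $R=\min(\rho/3,L/4)$. Then $R\ge R_0$, and $R\ge c\rho$ because $\rho\le\sqrt d\,L$. The balls $B=B_R(z)$ and $B'=B_R(z')$ are disjoint.

Let $w$ solve $-\nabla\cdot a\nabla w=\nabla\cdot(1_B\nabla v)$ on $\mathbb T$. The energy estimate gives $\|\nabla w\|_{L^2}\le\|\nabla v\|_{L^2(B)}$. The function $w$ solves the homogeneous equation in $B'$. By the symmetry of $a$ and (1.6),
$$\|\nabla v\|_{L^2(B)}^2=-\int\nabla v\cdot a\nabla w=\int g\cdot\nabla w\le\|g\|_{L^2}\big(K(z';a)R^{-d}\big)^{1/2}\|\nabla v\|_{L^2(B)}.$$
Finally, $v$ solves the homogeneous equation in $B$, so a second use of (1.6) gives the result. ∎

**Proof of Proposition 1.3.** Let $U=\xi+\nabla\phi$ and $U'=\xi+\nabla\phi'$ be the minimizing fields for two coefficients $a$ and $a'$. Testing each equation with $\phi-\phi'$ gives $F(a')=\langle U\cdot a'U'\rangle$ and $F(a)=\langle U'\cdot aU\rangle$. Hence
$$F(a')-F(a)=\langle U'\cdot(a'-a)U\rangle. \tag{A.1}$$

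Let $U^{ij}$ be the field for $a^{ij}$. We have $\int_{\mathbb T}|U^{ij}|^2\le\Lambda|\mathbb T|\le\Lambda(2L)^d$. Applying (1.6) with $R=L/4$ gives
$$\int_{\widetilde Q_z}|U^{ij}|^2+\int_{\widetilde Q_{z'}}|U^{ij}|^2\le CK. \tag{A.2}$$
The first assertion follows from (A.1) and (A.2).

For the second, apply (A.1) twice. The mixed difference equals
$$\frac1{|\mathbb T|}\int_{\widetilde Q_z}\Big[(U^{11}-U^{10})\cdot\beta U^{01}+U^{10}\cdot\beta\,(U^{01}-U^{00})\Big].$$
For $i\in\{0,1\}$, the field $U^{i1}-U^{i0}$ is the gradient of a periodic solution of
$$-\nabla\cdot a^{i0}\nabla v=\nabla\cdot(\beta'U^{i1}).$$
By Lemma A.2 and (A.2), its norm in $L^2(\widetilde Q_z)$ is at most $CK^{3/2}\rho^{-d}$. One more use of (A.2) completes the proof. ∎

**Proof of Proposition 1.4.** For $0\le j\le d$, let $\mathbb T^{(j)}$ be the torus whose first $j$ sides are $2L$ and whose other sides are $L$. Let $E_j$ be the mean of $F$ on $\mathbb T^{(j)}$ for independent $b$-digit labels. We claim that
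$$|E_j-E_{j-1}|\le CL^{-d}. \tag{A.3}$$

Split the sites of $\mathbb T^{(j)}$ into pairs $\{z,z+Le_j\}$. By uniqueness of the minimizing field, repeating a cell periodically does not change $F$. Thus $E_{j-1}$ is the mean of $F$ on $\mathbb T^{(j)}$ when the two labels of each pair are equal and different pairs are independent.

We now make the two labels of a pair independent, one pair at a time. Display only the labels of the current pair, and let $Y,Y'$ be independent labels. By exchangeability, one step changes the mean by
$$\mathbb E[F(Y,Y')-F(Y,Y)]=-\tfrac12\,\mathbb E\big[F(Y,Y)-F(Y,Y')-F(Y',Y)+F(Y',Y')\big].$$
The two sites are at distance $L\ge3R_0$, so Proposition 1.3 applies.

No pair has both of its sites at $\ell^\infty$-distance less than $L/2$ from a given site. In each of the four configurations, the labels in such a neighborhood are therefore independent and uniform. Lemma A.1 gives $\mathbb EK^2\le C$. Each step thus costs at most $CL^{-d}/|\mathbb T^{(j)}|$, and there are $|\mathbb T^{(j)}|/2$ steps. This proves (A.3).

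Summing (A.3) over $j$, and then over the sides $L,2L,4L,\dots$, gives
$$|\mathbb E_bA_L-\mathbb E_bA_{2^kL}|\le CL^{-d}\qquad\text{for all }k.$$
By (1.5), (H3) and Jensen's inequality, $|\mathbb E_bA_{2^kL}-\mathbb EA_{2^kL}|\le C2^{-\gamma b/q}$. Let $k\to\infty$ and use (1.3). ∎

## Appendix B. Proofs of Approximation Theorems

**Proof of Proposition 3.2.** Write $\theta^s$ for the state after $s$ steps, and note that $\eta^2S\le9\log M$.

Consider one step, from $\theta$ to $\theta'$. Conditionally on $\theta$ and $\Pi$, we have
$$\mathbb E_\zeta h=0,\qquad \mathbb E_\zeta hh^T=I-\Pi,\qquad |h|\le\sqrt M.$$
In particular $\eta|h_e|<1$, so that $\theta'\in(0,1)^M$. Checking the two values of each bit gives the exact identity
$$\frac{\mathbb P_{\theta'}(\omega)}{\mathbb P_\theta(\omega)}=\prod_e(1+\eta h_e\widehat\omega_e)=1+\eta\,h\cdot\widehat\omega+\frac{\eta^2}2\sum_{e\ne e'}h_eh_{e'}\widehat\omega_e\widehat\omega_{e'}+\mathcal R. \tag{B.1}$$
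Since $\sum_e|\eta h_e\widehat\omega_e|\le\eta M\le1$, the remainder satisfies $|\mathcal R|\le(\eta M)^3=\eta^2M^{-2}$.

*Step 1: comparison with the uniform measure.* Averaging (B.1) over $\zeta$ gives
$$\mathbb E_\zeta\frac{\mathbb P_{\theta'}(\omega)}{\mathbb P_\theta(\omega)}\le1-\frac{\eta^2}2|\Pi\widehat\omega|^2+\frac{\eta^2}2\sum_e\Pi_{ee}\widehat\omega_e^2+\eta^2M^{-2}\le1+\eta^2m.$$
Here we discarded the negative term and used $\operatorname{tr}\Pi\le m$. Iterating,
$$\mathbb E\,\mathbb P_{\theta^s}(\omega)\le M^{9m}\,\mathbb P(\omega)\qquad\text{for all }\omega\text{ and all }s\le S. \tag{B.2}$$
For $s=S$ this is the bound on $\nu$.

We always have $\Delta\le4M$. By (B.2) and the hypothesis,
$$\mathbb E\,\mathbb P_{\theta^s}(\Delta>\delta)\le M^{-3},\qquad \mathbb E\,\mathbb E_{\theta^s}\Delta\le\delta+4M^{-2}\le3\delta. \tag{B.3}$$

*Step 2: almost all bits become decided.* Put $W(\theta)=\sum_e\sqrt{D_e}$. With $x=\eta h_e$, we have
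$$D_e'=D_e(1+y),\qquad y=x(1-2\theta_e)-x^2D_e.$$
Use the inequality $\sqrt{1+y}\le1+\frac y2-\frac{y^2}8+\frac{y^3}{16}$ and the identity $(1-2\theta_e)^2=1-4D_e$. They give
$$\sqrt{D_e'}\le\sqrt{D_e}\Big(1+\tfrac12x(1-2\theta_e)-\tfrac18x^2+|x|^3\Big).$$
Now $\mathbb E_\zeta h_e^2=1-\Pi_{ee}$, $\sqrt{D_e}\le\frac12$ and $\sum_e|h_e|^3\le M^{3/2}$. Therefore
$$\mathbb E_\zeta W(\theta')\le\Big(1-\frac{\eta^2}8\Big)W(\theta)+\eta^2\Big(\frac m{16}+M^{-2}\Big).$$
Since $W(\theta^0)=M/2$ and $\eta^2S\ge8\log M$, it follows that
$$\mathbb EW(\theta^S)\le\tfrac12+\tfrac m2+8M^{-2}\le3m. \tag{B.4}$$

*Step 3: the means hardly move.* Fix $F=F_j$ and $V=V_j$. Let $H$ be the symmetric matrix with zero diagonal and off-diagonal entries
$$H_{ee'}=\mathbb E_\theta[F\widehat\omega_e\widehat\omega_{e'}]=D_eD_{e'}\,\mathbb E_\theta[\partial_e\partial_{e'}F].$$
The operator norm of a symmetric matrix is at most its largest absolute row sum. Hence $\|H\|\le M$ and $\|H\|\le\frac1{16}\mathbb E_\theta\Delta$.

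Since $\operatorname{tr}H=0$, we have $\mathbb E_\zeta[h\cdot Hh]=-\operatorname{tr}(\Pi H)$. By (B.1),
$$\mathbb E_{\theta'}F-\mathbb E_\theta F=Z-\frac{\eta^2}2\operatorname{tr}(\Pi H)+\mathbb E_\theta[F\mathcal R],$$
where
$$Z=\eta\,h\cdot V+\frac{\eta^2}2\big(h\cdot Hh-\mathbb E_\zeta[h\cdot Hh]\big).$$

We sum the three terms over the $S$ steps.

- The variables $Z$ are martingale differences. By (3.1), $\mathbb EZ^2\le2\eta^2M^{-2}+2\eta^4M^4\le4\eta^2M^{-2}$. Their sum has mean absolute value at most $6M^{-1}\sqrt{\log M}$.
- We have $|\operatorname{tr}(\Pi H)|\le m\|H\|$. By (B.3), these terms contribute at most $m\delta\log M$ in mean.
- The remainders contribute at most $9M^{-2}\log M$.

As $\delta\ge1/M$, we conclude that
$$\mathbb E\,|\mathbb E_{\theta^S}F-\mathbb EF|\le Cm\,\delta\log M. \tag{B.5}$$

*Step 4: the final sample.* The difference between $F$ and its average over bit $e$ is $\widehat\omega_e\,\partial_eF$, and $\partial_eF$ does not depend on that bit. Averaging over the bits one at a time gives
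$$\mathbb E_\theta|F-\mathbb E_\theta F|\le\sum_e2D_e\,\mathbb E_\theta|\partial_eF|\le W(\theta)\big(\delta+4M\,\mathbb P_\theta(\Delta>\delta)\big).$$
Take $\theta=\theta^S$ and use (B.3), (B.4) and $W\le M/2$. The mean of the right side is at most $3m\delta+2/M\le5m\delta$. Together with (B.5), this proves the proposition. ∎

The next lemma reduces the supremum over $t$ to finitely many values. Let $\mathcal T_k\subset[-1,1]^P$ be the tensor grid with $k+1$ Chebyshev points in each coordinate.

**Lemma B.1.** *The map $t\mapsto A_L(X;t)$ is holomorphic and bounded by $C$ on a complex neighborhood of $[-1,1]^P$ that does not depend on $L$ or $X$. If $g$ is holomorphic and bounded by $C$ on this neighborhood, then*
$$\sup_{[-1,1]^P}|g|\le C\big(\log(k+2)\big)^P\Big(\max_{\mathcal T_k}|g|+e^{-ck}\Big).$$

*Proof.* By (H2) and Cauchy's estimate, there is a fixed neighborhood on which the coefficient is within $\frac12$ of its value at a real point of the cube. There the sesquilinear form of the cell problem is coercive with constant $\frac12$, and it depends holomorphically on $t$. By the Lax–Milgram lemma, $A_L\xi=\langle a(\xi+\nabla\phi)\rangle$ is holomorphic and bounded.

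For the second statement, truncate the Chebyshev series of $g$ at degree $k$ in each variable. The error is at most $Ce^{-ck}$. The Lebesgue constant of $\mathcal T_k$ is at most $C(\log(k+2))^P$; see [22, Chapters 8 and 15] for the one-dimensional bounds. Combining these two facts gives the result. ∎

**Proof of Theorem 3.3.** Choose integers $b$ and $k$ of order $\log L$ such that $2^{-\gamma b/q}\le L^{-d}$ and such that the term $e^{-ck}$ in Lemma B.1 is at most $L^{-d}$. Identify a cell with $b$-digit labels with its $M=rbN$ digits. Then $\mathbb P_b$ is the uniform measure on $\{0,1\}^M$, and $\log M\le C\log L$.

Let $F_1,\dots,F_m$ be the functions
$$X\mapsto\Lambda^{-1}\,\xi\cdot A_L(X;t)\xi,\qquad t\in\mathcal T_k,\quad \xi\in\{e_i\}\cup\{(e_i+e_{i'})/\sqrt2:\ i<i'\}.$$
They take values in $[0,1]$, and $m\le C(\log L)^P$.

Apply Lemma B.1 to $\xi\cdot(A_L(X;\cdot)-\mathbb E_bA_L)\xi$, and then apply Proposition 1.4. These vectors $\xi$ determine a symmetric matrix, and $(\log(k+2))^P\le C\log L$. Hence
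$$\mathcal E(X)\le C\log L\,\Big(\sum_{j=1}^m|F_j(X)-\mathbb E_bF_j|+L^{-d}\Big). \tag{B.6}$$

It remains to bound $\Delta$. Let $K^*(X)$ be the maximum of $K(z;a)$ over all sites $z$, all $t\in\mathcal T_k$, and all cells that differ from $X$ in at most two digits. Flipping a given set of digits preserves $\mathbb P_b$. Lemma A.1 and a union bound therefore give
$$\mathbb P_b(K^*>y)\le CNmM^2e^{-c\sqrt y}.$$
This is at most $M^{-9m-3}$ for $y=C(m\log L)^2$, with $C$ large.

Proposition 1.3(1) gives $|\partial_eF_j|\le CK^*/N$. Let $e,e'$ be digits at sites whose distance is $\rho$. Then
$$|\partial_e\partial_{e'}F_j|\le C(K^*)^2N^{-1}(1+\rho)^{-d}.$$
For $\rho\ge3R_0$, the two digits affect disjoint regions, and this is Proposition 1.3(2). For $\rho<3R_0$, it follows by bounding the mixed difference by two first differences.

Each site has $rb$ digits, and the sum of $(1+\rho)^{-d}$ over the torus is at most $C\log L$. Thus $\Delta\le C(K^*)^2N^{-1}(\log L)^2$, and the hypothesis of Proposition 3.2 holds with
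$$\delta=CN^{-1}m^4(\log L)^6.$$

Proposition 3.2 and (B.6) now give
$$\mathbb E_\nu\,\mathcal E\le Cm^2(\log L)^2\,\delta\le CL^{-d}(\log L)^{6P+8}. \tag{B.7}$$
By Markov's inequality, (3.2) holds with $\nu$-probability at least $\frac12$ after doubling the constant. Since $\nu\le M^{9m}\mathbb P_b$, it holds with $\mathbb P_b$-probability at least
$$\tfrac12M^{-9m}\ge\exp\big(-C(\log L)^{P+1}\big).$$
In particular, a cell satisfying (3.2) exists. ∎

**Proof of Theorem 3.5.** Let $\vartheta\in N^{-1}\mathbb Z$ be the fraction of sites of the cell with $X_z<p$. Put
$$g(t)=e_1\cdot\big(A_L(X;t)-\overline A(t)\big)e_1.$$
By Lemma B.1 and Vitali's theorem, $\overline A$ is holomorphic and bounded on a fixed neighborhood of $[-1,1]$, and the derivatives converge in (1.3).

At $t=0$ the coefficient is constant and the minimizing field is $e_1$. Hence (A.1) shows that the derivative of $e_1\cdot A_Le_1$ at zero is $\vartheta$. Taking expectations and limits, the derivative of $e_1\cdot\overline Ae_1$ at zero is $p$. Thus $g'(0)=\vartheta-p$.

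Let $g_k$ be the Chebyshev truncation of $g$ of degree $k$. Both $\sup_{[-1,1]}|g-g_k|$ and $|g'(0)-g_k'(0)|$ are at most $Ce^{-ck}$. Bernstein's inequality gives $|g_k'(0)|\le k\sup_{[-1,1]}|g_k|$. For a suitable $k$ of order $\log L$, we obtain
$$N^{-1}\operatorname{dist}(pN,\mathbb Z)\le|\vartheta-p|\le C\,\mathcal E(X)\log L+N^{-2}.$$

If $p$ is rational with denominator $v$, then $\operatorname{dist}(pL^d,\mathbb Z)\ge1/v$ whenever $L\equiv1\pmod v$. If $p$ is irrational, Weyl's equidistribution theorem gives $\operatorname{dist}(pL^d,\mathbb Z)\ge\frac14$ on a set of density $\frac12$. Discarding finitely many values of $L$ completes the proof. ∎

**Proof of Corollary 3.6.** For each integer $\lambda\ge1$, apply Theorem 3.3 to the parametrization (2.1). Let $C_\lambda$ be the resulting constant; the power of the logarithm does not depend on $\lambda$.

For large $L$, use the cell associated with the largest $\lambda\le L$ such that $C_\lambda\le\log L$. This $\lambda$ tends to infinity with $L$. After multiplication by a constant, any compact set of positive definite conductivities lies between $I$ and $(1+\lambda)I$ for all large $\lambda$. Both $A_L$ and $\overline A$ are homogeneous of degree one in the conductivities, and the result follows. ∎

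## Appendix C. Proofs for Microstructure Examples

The matrices (2.1) are polynomial in $t$ and lie between $I$ and $(1+d^2\lambda)I$ for real $t$. Hence (H1) and (H2) hold in all three examples. We check the range and (H3).

For checkerboards, take $\ell=0$ and divide $[0,1)$ into intervals of lengths $p_1,\dots,p_n$. Truncation changes the phase only when the label is within $2^{-b}$ of an endpoint. Thus (H3) holds with $\gamma=1$.

For inclusions, take $\ell=2$. Truncation changes each center and radius by at most $C2^{-b}$. It therefore changes the union of the balls, inside $Q_0$, by a set of volume at most $C2^{-b}$.

For polycrystals, the seed nearest to $x$ lies within distance $\sqrt d$, so we may take $\ell=d+1$. Ties are broken in the lexicographic order of the sites. Truncation moves each seed by at most $\epsilon=\sqrt d\,2^{-b}$.

The nearest seed to a fixed $x$ can then change only if two of the boundedly many candidates have distances to $x$ that differ by at most $2\epsilon$. The seeds are independent and have bounded densities, so this event has probability at most $C\epsilon$. Outside this event, the coefficient at $x$ changes by at most $C2^{-\gamma b}$, where $\gamma\le1$ is the Hölder exponent of the rotation. This proves (H3).

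## Appendix D. Implementation Details

**Proof of Theorem 3.4.** Run the balancing walk for the functions in the proof of Theorem 3.3. The bound (B.7) holds for any choice of projections satisfying (3.1). It therefore suffices to compute such projections.

For large $L$, the solver gives functions $\widetilde F_j$ with $|\widetilde F_j-F_j|\le M^{-2}$. At each step, draw $8M^3$ independent samples from $\mathbb P_\theta$, and let $\widetilde V_j$ be the empirical mean of $\widetilde F_j\widehat\omega$.

Since $|\widehat\omega|^2\le M$, the squared bias of this estimate is at most $M^{-3}$. Its variance is at most $4M/(8M^3)$. Hence
$$\mathbb E|\widetilde V_j-V_j|^2\le M^{-2}.$$
Let $\Pi$ be the projection onto the span of the $\widetilde V_j$, computed by Gram–Schmidt orthogonalization. Then $(I-\Pi)V_j=(I-\Pi)(V_j-\widetilde V_j)$, and (3.1) follows. There are $O(M^{10}\log M)$ steps, so the number of operations and of calls to the solver is at most $L^C$.

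It remains to construct a solver for checkerboards. Rescale the cell to the unit torus. The coefficient is then constant on cubes of side $1/L$, so that
$$\|a(\cdot+y)-a\|_{L^q}\le C(L|y|)^{1/q}.$$
The minimizer for the translated coefficient is the translated minimizer. Proposition 1.1 therefore gives
$$\|\nabla\phi(\cdot+y)-\nabla\phi\|_{L^2}\le C(L|y|)^{1/q}.$$
Consequently, the mollification $\phi_\epsilon$ of $\phi$ at scale $\epsilon$ satisfies
$$\|\nabla(\phi-\phi_\epsilon)\|_{L^2}+\epsilon\|\nabla^2\phi_\epsilon\|_{L^2}\le C(L\epsilon)^{1/q}.$$

Consider continuous multilinear finite elements on a cubic mesh of size $\epsilon$ that refines the checkerboard. By the standard approximation estimate for $H^2$ functions, this space approximates $\phi$ to within $C(L\epsilon)^{1/q}$ in $H^1$. The discrete minimum in (1.2) thus exceeds the true minimum by at most $C(L\epsilon)^{2/q}$.

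Taking $\epsilon=L^{-C}$, with $C$ a sufficiently large integer, gives the accuracy $L^{-3d}$. The resulting linear systems have polynomial size and are solved by Gaussian elimination. ∎
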